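\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thmL}{Theorem}
\renewcommand{\thethmL}{\Alph{thmL}}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}
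\DeclareMathOperator{\im}{im}

\title[Witt canonical sheaves in mixed characteristic]{Torsion--freeness and vanishing for Witt canonical sheaves in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f \colon Y \to X$ be a proper morphism over a $p$--adic discrete valuation ring, with $Y$ regular and flat. We prove that the $p$--power torsion of $R^qf_*W_n\omega_Y$ is killed by a power of $p$ that does not depend on $n$. This gives Witt vector forms of Kollár's torsion--freeness and of Grauert--Riemenschneider vanishing in mixed characteristic, in every dimension. We deduce that $+$--rational singularities are Witt--rational, and we extend the congruence of Berthelot, Esnault and Rülling to models with such singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Much of the theory of singularities in characteristic zero rests on the following theorem. For a birational morphism, it is Grauert--Riemenschneider (GR) vanishing.

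\begin{thm*}[{\cite[Theorem 2.1]{Kol86}}]
Let $f \colon Y \to X$ be a proper surjective morphism of varieties over a field of characteristic zero, with $Y$ smooth. Then the sheaves $R^qf_*\omega_Y$ are torsion--free.
\end{thm*}

The analogue for regular schemes over a $p$--adic ring is false, even for smooth projective families of surfaces. Two results suggest that Witt vectors should repair it.

\begin{enumerate}
\item Over a perfect field, Baudin \cite{Bau25} proved that $R^q\pi_*W\omega_{Y,\bQ} = 0$ for $q > 0$ when $\pi \colon Y \to X$ is a resolution. In dimension at most three, and for projective varieties with isolated singularities, he also proved the stronger statement that a single power of $p$ kills $R^q\pi_*W_n\omega_Y$ for all $n$. This uniform statement is the one that controls Witt--rational singularities. Baudin, Bernasconi and Posva \cite[Theorem B]{BBP26} then proved a uniform torsion--freeness theorem for $R^1f_*W_n\cO$ in families over a curve.
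\item In mixed characteristic, Berthelot, Esnault and Rülling \cite{BER12} proved that if the generic fibre of a regular proper flat scheme has $H^i(\cO) = 0$, then its special fibre has $H^i(W\cO_\bQ) = 0$.
\end{enumerate}

For relative statements in mixed characteristic, the closest result is the coherent vanishing of Chatzistamatiou and Rülling \cite{CR15}, which concerns birational morphisms whose target is also regular.

In this paper we prove the uniform statement in mixed characteristic, for all proper morphisms and in all dimensions. Let $\Lambda$ be a complete discrete valuation ring with fraction field $K$ of characteristic zero, and with $F$--finite (for instance perfect) residue field $k$ of characteristic $p$. For a flat $\Lambda$--scheme $Y$, we write $Y_0$ for its special fibre, and $W_n\omega_Y$ for the dualizing sheaf of the scheme $W_nY$ of Witt vectors of $Y$ itself.

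\begin{thmL}\label{A}
Let $f \colon Y \to X$ be a proper morphism of separated $\Lambda$--schemes of finite type, with $Y$ regular and flat over $\Lambda$. Then there exists $e \geq 0$ such that $p^e$ kills the $p$--power torsion of
\[ R^qf_*W_n\omega_Y \]
for all $q \geq 0$ and $n \geq 1$.
\end{thmL}

There is no condition on $p$, on the ramification of $\Lambda$, on the special fibre of $Y$ or on the singularities of $X$.

\begin{rem*}
For $X = \Spec \Lambda$, the theorem says by duality that the torsion of $H^i(Y, W_n\cO_Y)$ has bounded exponent. Its length need not be bounded: if $Y$ lifts a non--classical Enriques surface, then the length of $H^2(Y, W_n\cO_Y)$ grows linearly with $n$. Some hypothesis on the singularities of $Y$ is necessary. Gluing two $k$--points of $\mathbb{P}^1_\Lambda$ gives a flat scheme with $H^1(W_n\cO) = W_n(k)$.
\end{rem*}

After inverting $p$, the scheme $W_nY$ becomes a disjoint union of $n$ copies of $Y_K$. Theorem \ref{A} therefore turns vanishing theorems on the generic fibre into uniform vanishing theorems on the model. Below, $[L]$ is the Teichmüller lift of a line bundle $L$.

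\begin{thmL}\label{B}
Let $Y$ be a regular, integral, separated, flat $\Lambda$--scheme of finite type, and let $d = \dim Y_K$.
\begin{enumerate}
\item If $\pi \colon Y \to X$ is an alteration, then there exists $e \geq 0$ such that
\[ p^e \cdot R^q\pi_*W_n\omega_Y = 0 \quad\text{and}\quad p^e \cdot R^q\pi_*W_n\omega_{Y_0} = 0 \]
for all $q > 0$ and $n \geq 1$.
\item If $Y$ is projective and $L$ is a semi--ample line bundle on $Y$, then there exists $e \geq 0$ such that
\[ p^e \cdot H^q(Y, W_n\omega_Y \otimes [L]) = 0 \]
for all $q > d - \kappa(Y_K, L_K)$ and $n \geq 1$.
\end{enumerate}
\end{thmL}

\subsection{First applications}

Witt--rational singularities were introduced over perfect fields in \cite{BE08, CR12}. We extend the definition to mixed characteristic in Definition \ref{def_Witt_rat}. Theorem \ref{equivalences} proves the analogues of the criteria of Kempf and Kovács \cite{Kov00} for them, in every dimension.

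These criteria apply to the singularities that arise from perfectoid methods. We call a normal scheme $X$ \emph{$+$--rational} if it is Cohen--Macaulay and the trace $\pi_*\omega_{X'} \to \omega_X$ is surjective for every alteration $\pi \colon X' \to X$. For example, a normal proper flat $\Lambda$--scheme is $+$--rational if its local rings are splinters, or if its special fibre is $F$--rational (Remark \ref{examples}).

\begin{thmL}\label{C}
Let $X$ be a normal, integral, separated, flat $\Lambda$--scheme of finite type. Assume either that $X$ is $+$--rational, or that it is Cohen--Macaulay, of klt type, and admits a resolution. Then $X$ has Witt--rational singularities. In particular, for any resolution $\pi \colon Y \to X$, one power of $p$ kills $R^i\pi_*W_n\cO_Y$ for all $i > 0$ and $n \geq 1$.
\end{thmL}

It follows that the congruence of \cite{BER12} does not need a regular model. This matters because regular models are not known to exist in general.

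\begin{thmL}\label{D}
Assume that $k$ is finite, and let $k'/k$ be a finite extension. Let $X$ be a proper $\Lambda$--scheme as in Theorem \ref{C}, or more generally with Witt--rational singularities.
\begin{enumerate}
\item The class of $|X(k')|$ modulo $|k'|$ depends only on the function field of $X_K$.
\item If $X_K$ is geometrically connected and $H^i(X_K, \cO) = 0$ for all $i > 0$, then
\[ |X(k')| \equiv 1 \pmod{|k'|}. \]
\end{enumerate}
\end{thmL}

We do not prove the expectation of \cite{Bau25} that all klt singularities are Witt--rational, nor its analogue in mixed characteristic: Theorem \ref{C} needs the Cohen--Macaulay hypothesis.

\subsection{Ideas from the proof}

The proof in \cite{Bau25} uses Artin vanishing for rigid cohomology, and then the finite length of Cartier crystals. The first tool does not apply to a flat $\Lambda$--scheme. The second discards everything on which Frobenius is nilpotent, so it sees only slope zero, whereas a bound independent of $n$ involves all slopes in $[0,1[$. We proceed as follows.

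\begin{enumerate}
\item For $Y$ regular and projective, we show that a class in $H^i(Y, W\cO_Y)$ is torsion if its ghost components vanish on $Y_K$ (Theorem \ref{ghost}). In the semistable case, such classes span a sub--isocrystal of Hyodo--Kato cohomology that has slopes $< 1$ and lies in the first step of the Hodge filtration. Weak admissibility forces it to be zero.
\item A Noetherian argument shows that the sheaves $R^qf_*W_n\omega_Y$ are all built from finitely many coherent sheaves (Lemma \ref{uniformity}). By induction on the dimension, unbounded torsion can then occur only at finitely many closed points.
\item At such a point, we pass to a generic cyclic cover and apply (1) to local cohomology classes. Using Witt vectors that vanish to order $p^{-j}$ along the ramification divisor, we find that $F^j$ is divisible by $p^j$ up to a constant. So Frobenius has slopes $\geq 1$ on a module where the Verschiebung is topologically nilpotent, and this module must be torsion.
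\end{enumerate}

Step (1) refines the comparison of Newton and Hodge polygons in \cite{BER12}, and it uses their trace theorem. Esnault had suggested that their method might give Witt vanishing theorems for liftable varieties (see the introduction of \cite{Bau25}). The use of cyclic covers goes back to \cite{Kol86}, and the fractional ideals in step (3) are a mixed characteristic form of Tanaka's Witt divisorial sheaves \cite{Tan22}. The reduction to the projective case and the formal part of Section \ref{sec_app} follow the pattern of \cite{CR12, Bau25}.

\subsection{Notations}

\begin{itemize}
\item A \emph{base ring} is a ring $\Lambda$ as above, with $K$, $k$ and a uniformizer $\varpi$. The induction passes through imperfect residue fields even if one starts with a perfect one.
\item Schemes over $\Lambda$ are separated and of finite type, unless they are visibly localizations or absolute integral closures. A \emph{variety} is an integral flat $\Lambda$--scheme $X$, and its \emph{relative dimension} is $\dim X_K$. We put $X_0 = X \otimes k$ and $X/p = X \otimes \bF_p$. An \emph{alteration} is a proper, surjective, generically finite morphism of varieties.
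\item \emph{Torsion} means $p$--power torsion. A family of objects is \emph{uniformly torsion} if one power of $p$ kills all of them. For complexes whose cohomology lies in a fixed finite range of degrees, this can be checked on cohomology sheaves.
\item For an abelian group $H$, we put $\ol{H} = H/\bigcap_j p^jH$.
\end{itemize}

\section{Preliminaries on Witt theory}

\subsection{Witt schemes in mixed characteristic}

For a ring $A$, we have the Frobenius $F \colon W_{n+1}(A) \to W_n(A)$, the Verschiebung $V \colon W_n(A) \to W_{n+1}(A)$, the Teichmüller map $[\,\cdot\,]$, and the ghost components
\[ w_j(a_0, a_1, \dots) = \sum_{r \leq j} p^ra_r^{p^{j-r}}. \]
They satisfy $FV = p$, $aV(b) = V(F(a)b)$ and $w_j = w_0F^j$. The identity $VF = p$ holds for $\bF_p$--algebras, but not in general.

Fix a Cohen ring $C \subseteq \Lambda$ and a lift $\varphi \colon C \to C$ of Frobenius. Since $k$ is $F$--finite, $\varphi$ is finite and flat. There is a unique ring map $C \to W(C)$ with ghost components $\varphi^j$. It makes $W_n(A)$ a $C$--algebra for every $\Lambda$--algebra $A$. Restriction is then $C$--linear and $F$ is $\varphi$--linear.

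\begin{lem}\label{Witt_schemes}
Let $X$ be a $\Lambda$--scheme.
\begin{enumerate}
\item The spectra of the rings $W_n\cO_X(U)$, for $U \subseteq X$ affine open, glue to a separated $C$--scheme $W_nX$ of finite type. The maps $W_nX \to W_{n+1}X$ given by restriction and by $F$ are finite.
\item The maps $w_j \colon X \to W_nX$, $0 \leq j < n$, are finite and jointly surjective. They identify $W_nX[1/p]$ with $n$ copies of $X_K$, and $w_0$ identifies the topological spaces of $X_0$ and $(W_nX)/p$.
\item The functor $W_n$ preserves proper morphisms. A line bundle $L$ on $X$ lifts to a line bundle $[L]$ on $W_nX$, with $F^*[L] = [L]^p$. If $X$ is proper and $L$ is ample, then $[L]$ is ample.
\end{enumerate}
\end{lem}

\begin{proof}
This is standard (compare \cite[Appendix A]{LZ04}). Gluing follows from $W_n(A[1/g]) = W_n(A)[1/[g]]$. The $j$--th graded piece of the $V$--filtration of $W_n(A)$ is $A$, viewed as a module through $w_j$. So if $x_1, \dots, x_m$ generate $A$ over $\Lambda$, then $W_n(A)$ and these graded pieces are finite over the $C$--algebra generated by the $[x_i]$. This gives the finiteness statements. The ghost map has nilpotent kernel and is an isomorphism when $p$ is invertible, and $V(a)V(b) = pV(ab)$. This gives (2). Separatedness, properness and ampleness can be checked after the finite surjection $\coprod_j X \to W_nX$.
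\end{proof}

The cohomology of a coherent sheaf on $W_nX$, with or without supports, is computed by \v{C}ech complexes on open sets of the form $W_nU$. We therefore do not distinguish between the structure sheaf of $W_nX$ and the Zariski sheaf $W_n\cO_X$ on $X$, and we write $f_*$ for $(W_nf)_*$.

Inverse limits are exact on systems of Artinian modules, and on systems of finitely generated $C$--modules. We use this freely. In particular, $H^i(X, W\cO_X) = \varprojlim H^i(X, W_n\cO_X)$ for $X$ proper, and this group is $V$--adically separated.

\begin{lem}\label{special_fibre}
Let $1 \leq n \leq \infty$.
\begin{enumerate}
\item If $X$ is flat over $\Lambda$, there is a natural exact sequence of abelian sheaves
\[ 0 \to \prod_{0 \leq j < n} \cO_X \to W_n\cO_X \to W_n\cO_{X/p} \to 0, \]
where $(b_j)$ is sent to the Witt vector with ghost components $p^{j+1}b_j$.
\item If $E \subseteq E'$ is a nilpotent thickening of $\bF_p$--schemes, then the kernel of $W_n\cO_{E'} \to W_n\cO_E$ is killed by a power of $p$ independent of $n$.
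\end{enumerate}
\end{lem}

\begin{proof}
Since $r + p^{j-r} \geq j + 1$, the expression $p^{-j-1}w_j(pa_0, pa_1, \dots)$ is $a_j$ plus an integral polynomial in $a_0, \dots, a_{j-1}$. This proves (1). The kernel in (2) is killed by some $F^c$, hence by $V^cF^c = p^c$.
\end{proof}

\subsection{Witt dualizing complexes}

Let $X$ be a variety of relative dimension $d$, and let $g_n \colon W_nX \to \Spec C$ be the structure map. We set
\[ W_n\omega_X^\bullet = g_n^!C, \qquad W_n\omega_X = \cH^{-d}(W_n\omega_X^\bullet). \]
Up to isomorphism these do not depend on $C$ and $\varphi$, by uniqueness of the canonical module of the local ring $W_n(\Lambda)$. Similarly, $W_n\omega_{X_0}$ denotes the dualizing sheaf of $W_nX_0$.

Fix an isomorphism $\varphi^!C \cong C$. The Grothendieck dual of the sequence $0 \to F^a_*W_b\cO_X \xrightarrow{V^a} W_{a+b}\cO_X \to W_a\cO_X \to 0$ is then an exact triangle
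\begin{equation}\label{triangle}
W_a\omega_X^\bullet \to W_{a+b}\omega_X^\bullet \to F^a_*W_b\omega_X^\bullet \xrightarrow{+1}.
\end{equation}
In particular, $W_n\omega_X^\bullet = W_n\omega_X[d]$ if $X$ is Cohen--Macaulay.

Now let $f \colon Y \to X$ be a proper morphism of $\Lambda$--schemes, where $Y$ is a disjoint union of regular varieties of relative dimension $d$. We write
\[ \cM_n^q = R^qf_*W_n\omega_Y, \qquad \cT_n^q = \text{the torsion subsheaf of } \cM_n^q. \]
For $x \in X_0$, let $H^i_x(Y, W_n\cO)$ be the local cohomology of the stalk of $Rf_*W_n\cO_Y$ at $x$. It is an Artinian $W_n(\cO_{X,x})$--module. Local duality and Grothendieck duality identify its Matlis dual with the completed stalk of $\cM_n^q$ at $x$, where $q = d + 1 - i - \dim\ol{\{x\}}$. Hence
\begin{equation}\label{local_duality}
\ol{H^i_x(Y, W_n\cO)} \quad\text{is Matlis dual to}\quad (\cT_n^q)_x^\wedge.
\end{equation}

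\begin{defn}
We say that $f$ is \emph{bounded at $x \in X_0$} if the stalks $(\cT_n^q)_x$, for all $q$ and $n$, are uniformly torsion. Equivalently, the groups $\ol{H^i_x(Y, W_n\cO)}$ are uniformly torsion.
\end{defn}

\begin{rem}\label{completion}
The groups $H^i_x(Y, W_n\cO)$ are unchanged by a flat local base change $\cO_{X,x} \to \cO_{X',x'}$ that induces an isomorphism on completions. For $n = 1$ this is flat base change, and the general case follows from the five lemma.
\end{rem}

\subsection{Uniformity in the length}

We keep the same notation. The next lemma plays the role that the finite length of Cartier crystals plays in \cite{Bau25}.

\begin{lem}\label{uniformity}
\leavevmode
\begin{enumerate}
\item There is a finite subset of $X_0$ that contains the associated points of all the sheaves $\cT_n^q$. In particular, Theorem \ref{A} holds for $f$ if $f$ is bounded at every point of $X_0$.
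\item If $X$ is projective and $L$ is ample, there exists $N_0$ such that $H^j(X, \cM_n^q \otimes [L]^N) = 0$ for all $j > 0$, $N \geq N_0$, $q$ and $n$.
\item The kernels of the maps $\cM_n^q \to \cM_{n'}^q$, for $n \leq n'$, are uniformly torsion.
\end{enumerate}
\end{lem}

\begin{proof}
Using \eqref{triangle}, put
\[ B_r^q = \ker(\cM_1^q \to \cM_{r+1}^q), \qquad Z_r^q = \im(\cM_{r+1}^q \to F^r_*\cM_1^q). \]
The $B_r^q$ form an increasing chain of coherent subsheaves of $R^qf_*\omega_Y$ on $X$. So there is an $r_0 \geq 1$ such that $B_r^q = B_{r_0}^q$ for all $r \geq r_0$ and all $q$.

Filter $W_n\omega_Y$ by the subsheaves $W_a\omega_Y$. By \eqref{triangle}, each subquotient $W_b\omega_Y/W_a\omega_Y$ is $F^a_*W_{b-a}\omega_Y$, compatibly with the filtrations. Consider the spectral sequence of this filtration for $Rf_*$. Its $a$--th initial term, for $0 \leq a < n$, is $F^a_*\cM_1^q$. After $r$ differentials, the cycles in this term are the pushforward of $Z^q_{\min(r,a)}$, and the boundaries are the pushforward of $B^q_{\min(r,n-1-a)}$. Taking $n = r + 2$, the last differential gives
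\[ F_*Z_r^q/Z_{r+1}^q \cong B_{r+1}^{q+1}/B_r^{q+1}. \]
Thus $Z_{r+1}^q = F_*Z_r^q$ for $r \geq r_0$.

The graded pieces of $\cM_n^q$ are the sheaves $Z_a^q/F^a_*B^q_{n-1-a}$. By the above, each of them has the form $u_*\mathcal{G}$, where $\mathcal{G}$ belongs to the finite list
\[ Z_a^q/F^a_*B_b^q, \qquad 0 \leq a, b \leq r_0, \]
and $u \colon W_{a+1}X \to W_nX$ is a composite of restriction and Frobenius maps. Such a map $u$ is finite, is the identity on the topological space of $X_0$, and pulls $[L]$ back to a positive power of $[L]$. This proves (1), and (2) follows from Serre vanishing for the finitely many sheaves $\mathcal{G}$.

The kernel in (3) is torsion, because $W_nX \to W_{n'}X$ is open and closed after inverting $p$. So we may assume that $n > r_0$. The map $\cM_n^q \to \cM_{n'}^q$ is an isomorphism on the $a$--th graded piece for $a < n - r_0$, so it is injective on the image of $\cM^q_{n-r_0}$. Its kernel therefore embeds in $F^{n-r_0}_*\cT^q_{r_0}$.
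\end{proof}

\section{The kernel of the ghost map}

The goal of this section is the following global statement.

\begin{thm}\label{ghost}
Let $Y$ be a regular projective variety over a base ring $\Lambda$, and let $i \geq 0$. Then the group
\[ G^i(Y) = \ker\Big( (w_j)_j \colon H^i(Y, W\cO_Y) \to \prod_{j \geq 0} H^i(Y_K, \cO) \Big) \]
is killed by a power of $p$.
\end{thm}

\subsection{Review of Hyodo--Kato cohomology}\label{sec_HK}

In this subsection, $k$ is perfect and $Y$ is projective and strictly semistable over $\Lambda$, with its usual log structure. Let $K_0 = W(k)[1/p]$, and let $D$ be the $i$--th log crystalline cohomology group of $Y_0$, tensored with $K_0$. It carries a Frobenius $\varphi$ with non--negative slopes, and a monodromy operator that lowers slopes by one. Let $S$ be the $p$--adically completed divided power envelope of $W(k)[u] \to \Lambda/p$, $u \mapsto \varpi$. We give it the log structure defined by $u$ and the Frobenius $u \mapsto u^p$. We use the following facts.

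\begin{enumerate}
\item[(HK1)] The map $H^i_{\mathrm{crys}}((Y/p)/S) \otimes \bQ \to D$ given by $u \mapsto 0$ has a $K_0$--linear, Frobenius equivariant section $s$. The composite of $s$ with the specialization $u \mapsto \varpi$ induces the Hyodo--Kato isomorphism $D \otimes_{K_0} K \cong H^i_{\mathrm{dR}}(Y_K)$. See \cite[Section 5]{HK94} and \cite[Section 4.4]{Tsu99}.
\item[(HK2)] Evaluation on the thickenings $W_nY_0$, that is, the projection of the logarithmic de Rham--Witt complex to degree zero, gives a map $D \to H^i(Y_0, W\cO) \otimes \bQ$. It restricts to an isomorphism on the part $D^{<1}$ of slopes $< 1$. See \cite[Theorem 4.19]{HK94} and the proof of \cite[Theorem 2.1]{BER12}.
\item[(HK3)] With the Hodge filtration, $D$ is weakly admissible, by \cite[Theorem 0.2]{Tsu99}. So if $D' \subseteq D$ is stable under Frobenius and monodromy, then the sum $t_H(D')$ of the jumps of the induced filtration on $D' \otimes K$ is at most the sum $t_N(D')$ of the slopes of $D'$.
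\end{enumerate}

Let $\theta \colon D \to H^i_{\mathrm{dR}}(Y_K) \to H^i(Y_K, \cO)$ be the Hyodo--Kato map followed by the quotient by $\mathrm{Fil}^1$.

\begin{lem}\label{lift}
There is an additive map $c \colon D \to H^i(Y, W\cO_Y) \otimes \bQ$ that lifts the map in \textup{(HK2)} and satisfies $w_j \circ c = \theta \circ \varphi^j$ for all $j \geq 0$.
\end{lem}

\begin{proof}
The ring $W_n\cO_Y$ is torsion--free, and the kernel of $w_0 \colon W_n\cO_Y \to \cO_{Y/p}$ is generated by $p$ and the image of $V$. This ideal has divided powers, since $V(a)^r = p^{r-1}V(a^r)$. Give $T_{n,m} = W_nY \otimes \bZ/p^m$ the Teichmüller lift of the log structure of $Y$. Through $u \mapsto [\varpi]$, it becomes an object of the log crystalline site of $Y/p$ over $S$. Evaluating on these objects and using the theorem on formal functions gives
\[ \mathrm{ev} \colon H^i_{\mathrm{crys}}((Y/p)/S) \to \varprojlim_{n,m} H^i(T_{n,m}, \cO) = H^i(Y, W\cO_Y). \]
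Put $c = \mathrm{ev} \circ s$. The required properties follow from the functoriality of evaluation, as we now check.

The map $F \colon T_{n,m} \to T_{n+1,m}$ is a morphism of log divided power thickenings that lifts the absolute Frobenius of $Y/p$. It covers the Frobenius of $S$, because $F[\varpi] = [\varpi]^p$. Hence $Fc = c\varphi$.

Next, $T_{1,m} = Y \otimes \bZ/p^m$ lies over $u \mapsto \varpi$, and evaluation on it is the projection of the log de Rham complex to $\cO$. Hence $w_0c = \theta$, and so $w_jc = w_0F^jc = \theta\varphi^j$.

Finally, $W_nY_0 \to T_{n,n}$ is a morphism of log divided power thickenings that lies over $u \mapsto 0$. Hence $c$ lifts the map in (HK2).
\end{proof}

\begin{prop}\label{ghost_semistable}
In this situation, the image of $G^i(Y)$ in $H^i(Y_0, W\cO) \otimes \bQ$ is zero.
\end{prop}

\begin{proof}
Let $D' \subseteq D^{<1}$ be the set of those $v$ for which the sequence $p^{-j}\theta(\varphi^jv)$ is bounded in the finite--dimensional $K$--vector space $H^i(Y_K, \cO)$. It is a $\varphi$--stable $K_0$--subspace, and the bound can be chosen uniformly on a lattice of $D'$.

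We claim that $D' = 0$. Let $v \in D'$. The elements $v_j = p^j\varphi^{-j}v$ lie in $D'$, and they tend to zero because the slopes of $D'$ are $< 1$. Hence
\[ \theta(v) = p^{-j}\theta(\varphi^jv_j) \longrightarrow 0, \]
so $\theta(v) = 0$. Thus $D' \otimes K \subseteq \mathrm{Fil}^1$. The monodromy vanishes on $D^{<1}$, so (HK3) applies and gives $\dim D' \leq t_H(D') \leq t_N(D')$. As all slopes of $D'$ are $< 1$, the claim follows.

Now let $\alpha \in G^i(Y)$, and let $v \in D^{<1}$ correspond to its image under (HK2). Then $c(v) - \alpha$ maps to zero in $H^i(Y_0, W\cO) \otimes \bQ$. By Lemma \ref{special_fibre}, some multiple $p^e(c(v) - \alpha)$ comes from $\prod_j H^i(Y, \cO_Y)$. Taking ghost components and using $w_j(\alpha) = 0$, we find that $p^e\theta(\varphi^jv)$ lies in the image of $p^{j+1}H^i(Y, \cO_Y)$ for all $j$. So $v \in D' = 0$.
\end{proof}

\subsection{Proof of Theorem \ref{ghost}}

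We need two tools to descend from the semistable case. The first is the trace theorem of Berthelot, Esnault and Rülling.

\begin{thm}[{\cite[Theorem 8.1]{BER12}}]\label{BER}
Let $g \colon Y' \to Y$ be a projective complete intersection morphism of virtual relative dimension zero between flat Noetherian $\bZ_{(p)}$--schemes with dualizing complexes. Assume that $g$ is finite locally free of constant positive rank over a scheme--theoretically dense open subset. Then the kernel of $H^i(Y/p, W\cO) \to H^i(Y'/p, W\cO)$ is torsion.
\end{thm}

The second deals with imperfect residue fields.

\begin{lem}\label{imperfect}
Let $E$ be a proper scheme over an $F$--finite field $k$, and let $\kappa$ be an algebraic closure of $k$. Then the classes in $H^i(E, W\cO)$ that become torsion in $H^i(E_\kappa, W\cO)$ are killed by a single power of $p$.
\end{lem}

\begin{proof}
Write $M$ and $M_\kappa$ for these two groups. The module $M_\kappa$ is finitely generated over the Noetherian ring $W(\kappa)[[V]]$ (see the proof of \cite[Proposition 2.10]{BBE07}). So its torsion is killed by a power of $p$, and it suffices to bound the kernel of $M \to M_\kappa$. For the same reason, the submodule $T \subseteq M_\kappa$ of elements killed by a power of $V$ is killed by some $V^r$.

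Choose $b_1, \dots, b_m \in T$ whose images span the image of $T$ in $H^i(E_\kappa, \cO)$. They are boundaries of classes in $H^{i-1}(E_\kappa, W_r\cO)$, and these classes are defined over a finite normal extension of $k$. Pulling back along such an extension has kernel killed by a power of $p$. For the Galois part this follows from the trace, and for the purely inseparable part from the identity $V^cF^c = p^c$. We may therefore assume that the $b_t$ come from elements $b_t \in M$ with $V^rb_t = 0$. In particular $p^rb_t = 0$.

Let $T' \subseteq M$ be the preimage of $T$, and let $\alpha \in T'$. The image of $\alpha$ in $H^i(E, \cO)$ lies in the $\kappa$--span of the $b_t$, hence in their $k$--span. So $\alpha = \sum [c_t]b_t + V\alpha'$ with $c_t \in k$ and $\alpha' \in M$. Then $V\alpha' \in T'$, so $\alpha' \in T'$. This shows that $p^rT' \subseteq V(p^rT')$. Since $M$ is $V$--adically separated, $p^rT' = 0$.
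\end{proof}

\begin{proof}[Proof of Theorem \ref{ghost}]
By \cite[Theorem 6.5]{dJ96}, there is an alteration $g \colon Y' \to Y$ with $Y'$ projective and strictly semistable over a finite extension $\Lambda'$ of $\Lambda$. Let $k'$ be the residue field of $\Lambda'$, let $\kappa$ be an algebraic closure of $k$, and let $\alpha \in G^i(Y)$.

For each $k$--embedding $\tau \colon k' \to \kappa$, choose a complete discrete valuation ring $\Lambda'_\tau$ over $\Lambda'$, with the same uniformizer and with residue extension $\tau$. Then $Y' \otimes_{\Lambda'} \Lambda'_\tau$ is strictly semistable. By Proposition \ref{ghost_semistable}, the pullback of $\alpha$ to its special fibre $Y'_\tau = Y' \otimes_{\Lambda',\tau} \kappa$ is torsion.

Likewise, choose a complete discrete valuation ring $\widetilde\Lambda$ over $\Lambda$ with uniformizer $\varpi$ and residue field $\kappa$. Since $Y$ and $Y'$ are regular, $g$ satisfies the hypotheses of Theorem \ref{BER}, and so does its flat base change to $\widetilde\Lambda$. Modulo $p$, the source and target of this base change are nilpotent thickenings of $\coprod_\tau Y'_\tau$ and of $Y \otimes \kappa$. So $\alpha$ becomes torsion on $Y \otimes \kappa$.

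By Lemma \ref{imperfect} and Lemma \ref{special_fibre}(2), there is an $e$, independent of $\alpha$, such that $p^e\alpha$ vanishes on $Y/p$. Thus $p^e\alpha$ comes from some $(b_j) \in \prod_j H^i(Y, \cO_Y)$. Each $b_j$ is torsion, because $w_j(\alpha)$ vanishes on $Y_K$. The torsion of $H^i(Y, \cO_Y)$ is killed by a power of $p$, so we are done.
\end{proof}

\section{Torsion--freeness for Witt canonical sheaves}

\subsection{First reductions}

To reduce Theorem \ref{A} to projective varieties, we need to split Witt trace maps. We use two theorems of Bhatt \cite[Theorems 3.1 and 5.1]{Bha20} (see also \cite[Section 3]{BMP23}). Let $(A, \fm)$ be an excellent normal local domain of mixed characteristic, and let $(\cdot)^+$ denote absolute integral closure. Then:
\begin{enumerate}
\item[(B1)] $H^i_\fm(A^+) = 0$ for $i < \dim A$;
\item[(B2)] for every alteration $X' \to \Spec A$, the map $A^+/p \to R\Gamma(X'^+, \cO/p)$ is an isomorphism.
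\end{enumerate}

\begin{lem}\label{Witt_trace}
Let $X$ be a $+$--rational variety and let $\pi \colon X' \to X$ be an alteration. Then the trace $\pi_*W_n\omega_{X'} \to W_n\omega_X$ is surjective for all $n$. It is an isomorphism if $\pi$ is birational.
\end{lem}

\begin{proof}
Surjectivity is clear after inverting $p$. Let $(A, \fm)$ be the local ring at a point of $X_0$, let $c = \dim A$, and replace $X'$ by its base change to $A$. By duality, we must show that $H^c_\fm(W_nA) \to H^c_\fm(X', W_n\cO)$ is injective. By (B2) and the five lemma, $H^c_\fm(X'^+, W_n\cO) = H^c_\fm(W_nA^+)$. So it suffices to show that
\[ H^c_\fm(W_nA) \to H^c_\fm(W_nA^+) \]
is injective. For $n = 1$, this is the dual of the hypothesis applied to finite covers. By (B1), we have $H^{c-1}_\fm(W_nA^+) = 0$, so $V^n \colon H^c_\fm(A^+) \to H^c_\fm(W_{n+1}A^+)$ is injective. The general case follows by induction on $n$.

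If $\pi$ is birational, the trace is also injective, because the only associated points of $W_n\omega_{X'}$ are the generic points of $W_nX'$.
\end{proof}

\begin{rem}\label{examples}
The proof shows that at a point of $X_0$, being $+$--rational amounts to $A$ being Cohen--Macaulay with $H^c_\fm(A) \to H^c_\fm(A^+)$ injective. This holds if $A$ is a splinter, by (B1). In particular, regular varieties are $+$--rational, by the direct summand theorem \cite{And18}. It also holds if $A$ is BCM--rational, and hence if $A/\varpi$ is $F$--rational \cite[Section 3]{MS21}. If $X$ is proper, all its closed points lie in $X_0$.
\end{rem}

\begin{lem}\label{section}
Let $g \colon Y' \to Y$ be an alteration of regular varieties, with $Y'$ quasi--projective. Then there are an integer $r \geq 1$ and maps $W_n\omega_Y \to Rg_*W_n\omega_{Y'}$, for all $n$, whose composite with the trace is multiplication by $r$.
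\end{lem}

\begin{proof}
Let $\Gamma$ be the group of a Galois closure of $K(Y')/K(Y)$. Normalizing the main component of the fibre product of the conjugates of $Y'$ in this Galois closure gives a quasi--projective variety $Y''$ with an action of $\Gamma$ and an alteration $Y'' \to Y'$. The quotient $Q = Y''/\Gamma$ is proper and birational over $Y$. Summing over $\Gamma$ gives a map $W_n\cO_{Y''} \to W_n\cO_Q$ that restricts to multiplication by $|\Gamma|$ on $W_n\cO_Q$. Dualizing it and using Lemma \ref{Witt_trace}, we obtain maps of sheaves
\[ W_n\omega_Y \cong W_n\omega_Q \to W_n\omega_{Y''} \to W_n\omega_{Y'}, \]
where pushforwards to $Y$ are omitted and the last map is the trace. Composing with $g_* \to Rg_*$ proves the lemma with $r = |\Gamma|$.
\end{proof}

\begin{lem}\label{reductions}
Fix $d \geq 0$.
\begin{enumerate}
\item If Theorem \ref{A} holds in relative dimension $d$ when $X$ and $Y$ are projective, then it holds in relative dimension $d$.
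\item Assume that Theorem \ref{A} holds in relative dimension $< d$ over all base rings. If $f \colon Y \to X$ is as in Theorem \ref{A} with $Y$ of relative dimension $d$, then $f$ is bounded at every non--closed point of $X_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $Y$ is connected and that $X$ is affine, so that $X$ is open in a projective scheme $\ol X$. Extend $f$ to a proper morphism $\ol Y \to \ol X$ with $\ol Y$ a variety. By \cite[Theorem 6.5]{dJ96}, $\ol Y$ has a regular projective alteration. Let $g \colon Y' \to Y$ be its restriction over $Y$. By assumption, the theorem holds for $fg$. Lemma \ref{section} gives maps $R^qf_*W_n\omega_Y \to R^q(fg)_*W_n\omega_{Y'}$ whose kernels are killed by $r$. So it holds for $f$.

(2) Let $x \in X_0$ be non--closed. After shrinking $X$, choose $t \colon X \to \bA^1_\Lambda$ sending $x$ to the generic point of $\bA^1_k$. The completion $\Lambda'$ of $\Lambda[t]_{(\varpi)}$ is a base ring. By excellence, $Y \times_{\bA^1} \Spec\Lambda'$ is regular. It is flat of relative dimension $d - 1$ over $\Lambda'$, or empty. We conclude by Remark \ref{completion}.
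\end{proof}

Bertini's theorem fails for the pullback of a very ample linear system to $Y$. We get around this by using the generic member, over a larger base ring.

\begin{constr}\label{cover}
Let $f \colon Y \to X$ be a morphism from a regular projective variety to a projective $\Lambda$--scheme, and let $\cO_X(1)$ be very ample. Put $\ell = 2$ if $p \neq 2$, and $\ell = 7$ if $p = 2$. Let $\zeta$ be a primitive $\ell$--th root of unity. Then $\Lambda[\zeta]$ is an unramified Galois extension of $\Lambda$ of degree prime to $p$.

Choose generating sections $s_0, \dots, s_m$ of $\cO_X(\ell)$. Let $T = \Spec \Lambda[\zeta][t_0, \dots, t_m]$, and let $\Lambda_1$ be the completed local ring of $T$ at the generic point of $T_0$. It is a base ring. Write $X_1$ and $Y_1$ for the base changes to $\Lambda_1$. Let $Z \to Y_1$ be the cyclic cover
\[ z^\ell = t_0f^*s_0 + \dots + t_mf^*s_m, \]
and let $h \colon Z \to X_1$ be the induced map.

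Over $T$, this equation defines a scheme that is smooth over $Y$, since locally one can solve for one of the $t_i$. By excellence, $Z$ is therefore regular. It is projective and flat over $\Lambda_1$, of the same relative dimension as $Y$. The ideal $I$ of the divisor $\{z = 0\}$ is isomorphic to $h^*\cO(-1)$. If $x_1 \in X_1$ lies over a closed point of $X$, then $x_1$ is closed and this divisor does not meet $h^{-1}(x_1)$.

Let $\sigma$ be the automorphism $z \mapsto \zeta z$. It acts trivially on $\cO_Z/I$. For a $\bZ_{(p)}$--module $H$ with an action of $\langle\sigma\rangle$, we write $H^-$ for the kernel of $1 + \sigma + \dots + \sigma^{\ell-1}$. It is a direct complement to the invariants.
\end{constr}

\begin{lem}\label{descent}
Let $x \in X$ be a closed point. Assume that the groups $\ol{H^i_{x_1}(Z, W_n\cO)^-}$, for all $i$, $n$ and all $x_1 \in X_1$ over $x$, are uniformly torsion. Then $f$ is bounded at $x$.
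\end{lem}

\begin{proof}
The invariants of $H^i_{x_1}(Z, W_n\cO)$ are $H^i_{x_1}(Y_1, W_n\cO)$. After trivializing $\cO(1)$ at $x_1$, the function $z$ is a unit near $h^{-1}(x_1)$. Multiplication by $[z]$ is then an automorphism of $H^i_{x_1}(Z, W_n\cO)$, and it carries the invariants into $H^i_{x_1}(Z, W_n\cO)^-$. So the groups $\ol{H^i_{x_1}(Y_1, W_n\cO)}$ are uniformly torsion.

It remains to show that a class $\alpha \in H^i_x(Y, W_n\cO)$ is divisible by $p^j$ if its image in $\bigoplus_{x_1} H^i_{x_1}(Y_1, W_n\cO)$ is. By Remark \ref{completion}, this direct sum is the colimit of the groups $H^i_{f^{-1}(x) \times U}(Y \times U, W_n\cO)$, over the affine open subsets $U \subseteq T$ that meet $T_0$. So $\alpha$ becomes divisible by $p^j$ over some $U$. Now $U$ has a point with values in an unramified Galois extension of $\Lambda$ of degree prime to $p$: take $\Lambda[\zeta]$ if $k$ is infinite, and a large enough extension of it if $k$ is finite. Restricting to this point and averaging over the Galois group shows that $\alpha$ is divisible by $p^j$.
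\end{proof}

\subsection{The case of a closed point}

\begin{prop}\label{key}
In Construction \ref{cover}, assume that $h$ is bounded at every non--closed point of the special fibre of $X_1$. Let $x \in X_1$ lie over a closed point of $X$, and let $i \geq 0$. Then the groups $\ol{H^i_x(Z, W_n\cO)^-}$, $n \geq 1$, are uniformly torsion.
\end{prop}

\begin{proof}
We work over the base ring $\Lambda_1$, with $C$ a Cohen ring of $\Lambda_1$. Let $d$ be the relative dimension of $Z$, let $q = d + 1 - i$, and let $\cT_n$ be the torsion subsheaf of $R^qh_*W_n\omega_Z$. Put
\[ H_n = H^i_x(Z, W_n\cO)^-, \qquad H = \varprojlim_n H_n, \qquad M = \varprojlim_n \ol{H_n}. \]
Then $H$ and $M$ are $W(\cO_{X_1,x})$--modules with operators $F$ and $V$. The map $H \to M$ is surjective, and $\bigcap_j V^jM = 0$.

\medskip
\noindent\emph{Step 1: comparison of local and global cohomology.}
By Lemma \ref{uniformity}(1) and our assumption, there are $e_0 \geq 0$ and a finite set $\Sigma \ni x$ of closed points such that $p^{e_0}\cT_n$ is supported in $\Sigma$ for all $n$. Choose $N = p^a$ large enough for Lemma \ref{uniformity}(2) to hold with $L = \cO(1)$. Let $[I]^N \subseteq W_n\cO_Z$ be the invertible ideal generated locally by $[z]^N$. It is isomorphic to $h^*[L]^{-N}$, and it equals $W_n\cO_Z$ near $h^{-1}(x)$. Let $E_n$ be the torsion subgroup of the finitely generated $C$--module $H^i(Z, [I]^N)$. Forgetting supports gives a map
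\[ \lambda_n \colon \bigoplus_{y \in \Sigma} \ol{H^i_y(Z, [I]^N)} \to E_n. \]
We claim that $p^{e_0}$ kills its kernel and cokernel.

Indeed, by Grothendieck duality over $C$, the Matlis dual of $E_n$ is the torsion subgroup of $H^q(Z, W_n\omega_Z \otimes h^*[L]^N)$. By the choice of $N$, the Leray spectral sequence identifies this subgroup with $H^0(X_1, \cT_n \otimes [L]^N)$. The dual of $\lambda_n$ is thus the map
\[ H^0(X_1, \cT_n \otimes [L]^N) \to \bigoplus_{y \in \Sigma} (\cT_n \otimes [L]^N)_y^\wedge. \]
The corresponding map for $p^{e_0}\cT_n$ is bijective, since that sheaf is supported in $\Sigma$. The claim follows.

\medskip
\noindent\emph{Step 2: there exists $e \geq 0$ such that}
\begin{equation}\label{slope}
p^eF^{j+a}M \subseteq p^jM \quad\text{for all } j \geq 1.
\end{equation}
For $\varepsilon \in p^{\bZ}$, define
\[ \cF_n^\varepsilon = \big\{ (a_0, \dots, a_{n-1}) \in W_n\cO_Z \ : \ a_r \in I^{\lceil p^r\varepsilon \rceil} \text{ for all } r \big\}. \]
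The polynomials defining the Witt vector operations are homogeneous when $a_r$ has weight $p^r$. Hence $\cF_n^\varepsilon$ is an ideal, and $F(\cF_{n+1}^\varepsilon) \subseteq \cF_n^{p\varepsilon}$. Moreover $\cF_n^N = [I]^N$, and there are exact sequences
\begin{equation}\label{fractional}
0 \to \cF^1_{n+a} \xrightarrow{V^j} \cF^{p^{-j}}_{n+a+j} \to W_jI \to 0.
\end{equation}
All these ideals are trivial near $h^{-1}(x)$. So forgetting supports sends $H$ to the $i$--th cohomology of each of them, compatibly with $F$. We denote all these maps by $\gamma$.

Let $\alpha \in H$. Its image in $H^i(Z, W\cO_Z)$ is supported on the special fibre, so its ghost components vanish on the generic fibre. By Theorem \ref{ghost}, this image is killed by $p^{e_1}$, with $e_1$ independent of $\alpha$. Since $\sigma$ acts trivially on $\cO_Z/I$, we have
\[ H^i(Z, W_jI)^- = H^i(Z, W_j\cO_Z)^-. \]
Therefore $p^{e_1}\gamma(\alpha)$ vanishes in $H^i(Z, W_jI)$ for every $j$. By \eqref{fractional}, we can write
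\[ p^{e_1}\gamma(\alpha) = V^j\beta \quad\text{in } H^i(Z, \cF^{p^{-j}}_{n+a+j}), \qquad\text{with } \beta \in H^i(Z, \cF^1_{n+a}). \]
Put $\alpha' = p^{e_1}F^{j+a}\alpha$. Applying $F^{j+a}$ gives
\[ \gamma(\alpha') = p^jF^a\beta \quad\text{in } H^i(Z, [I]^N). \]
The left side is torsion, so $F^a\beta \in E_n$. By Step 1, $p^{e_0}F^a\beta = \lambda_n(\mu)$ for some $\mu$. Then $p^{e_0}\alpha' - p^j\mu$ lies in the kernel of $\lambda_n$, so it is killed by $p^{e_0}$. Projecting to the direct summand $\ol{H_n}$, we find that the image of $p^{2e_0}\alpha'$ lies in $p^j\ol{H_n}$. This holds for every $n$, and $\varprojlim p^j\ol{H_n} = p^jM$. So \eqref{slope} holds with $e = 2e_0 + e_1$.

\medskip
\noindent\emph{Step 3: for some $b \geq 0$, the module $P = p^bM$ is torsion--free and satisfies $VF = p$.}
Let $M' = p^{e_0}M$ and $M'_n = p^{e_0}\ol{H_n}$, so that $M' = \varprojlim M'_n$. By \eqref{local_duality} and the choice of $e_0$, each $M'_n$ has finite length. So $M'/VM' = \varprojlim M'_{n+1}/VM'_n$ is an inverse limit of modules of finite length. It is also Artinian, being a quotient of $H/VH \subseteq H_1$. It therefore embeds in one term of the limit, and has finite length.

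Let $M'_{\mathrm{t}} \subseteq M'$ be the torsion submodule. Since $FV = p$, we have $M'_{\mathrm{t}} \cap VM' = VM'_{\mathrm{t}}$. So $M'_{\mathrm{t}}/VM'_{\mathrm{t}}$ is generated by finitely many elements of $M'_{\mathrm{t}}$, which are killed by some $p^c$. Then $p^cM'_{\mathrm{t}} \subseteq V(p^cM'_{\mathrm{t}})$, whence $p^cM'_{\mathrm{t}} = 0$. Thus $P = p^cM'$ is torsion--free.

Finally, $(VF - p)V = 0$, so the endomorphism $VF - p$ of $P$ factors through $P/VP$. This is a quotient of $M'/VM'$, hence is torsion. So $VF - p$ vanishes on $P$.

\medskip
\noindent\emph{Step 4: conclusion.}
Let $\alpha \in P$. By \eqref{slope}, $p^eF^{j+a}\alpha \in p^jP$. Applying $V^{j+a}$ gives $p^{e+j+a}\alpha \in p^jV^{j+a}P$. Since $P$ is torsion--free, $p^{e+a}\alpha \in V^{j+a}P$ for all $j$, so $\alpha = 0$. Hence $p^bM = 0$.

By the dual of Lemma \ref{uniformity}(3), the cokernels of $H_{n'} \to H_n$ are uniformly torsion. Since $H_n$ is Artinian, the image of $H$ in $H_n$ equals the image of $H_{n'}$ for $n' \gg n$. So the cokernels of $M \to \ol{H_n}$ are uniformly torsion, and therefore so are the $\ol{H_n}$.
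\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We argue by induction on the relative dimension $d$ of $Y$, over all base rings at once. By Lemma \ref{reductions}(1), we may assume that $X$ and $Y$ are projective and that $Y$ is connected. By Lemma \ref{reductions}(2), both $f$ and the morphism $h$ of Construction \ref{cover} are bounded at all non--closed points. By Proposition \ref{key} and Lemma \ref{descent}, $f$ is bounded at all closed points too. We conclude by Lemma \ref{uniformity}(1).
\end{proof}

\subsection{Proof of the vanishing theorems}

\begin{proof}[Proof of Theorem \ref{B}]
(1) By GR vanishing over $K$ and Lemma \ref{Witt_schemes}(2), the sheaves $R^q\pi_*W_n\omega_Y$ are torsion for $q > 0$. By Theorem \ref{A}, they are uniformly torsion. By duality, so are the groups $H^i_x(Y, W_n\cO)$ for $i \leq d$, $n \geq 1$ and all closed points $x \in X_0$. Lemma \ref{special_fibre} gives exact sequences
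\[ H^i_x(Y, W_n\cO) \to H^i_x(Y/p, W_n\cO) \to H^{i+1}_x(Y, \cO)^{\oplus n}, \]
and allows us to replace $Y/p$ by $Y_0$. So the groups $H^i_x(Y_0, W_n\cO)$ with $i < d$ are uniformly torsion. The scheme $Y_0$ is Cohen--Macaulay of pure dimension $d$. These groups are therefore the Matlis duals of the completed stalks of $R^{d-i}\pi_*W_n\omega_{Y_0}$.

(2) Let $P = \Spec_Y \bigoplus_{m \geq 0} L^m$ and $X = \Spec \bigoplus_{m \geq 0} H^0(Y, L^m)$. Then $P$ is regular. Since $L$ is semi--ample, $X$ is of finite type and $P \to X$ is proper. The fibre over the closed vertex $x \in X$ is, as a set, the special fibre $Y_0$ of the zero section.

The truncated Witt vectors of a $\bZ$--graded ring are graded by $\bZ[1/p]$. The part of degree $w$ consists of the vectors whose $r$--th component is homogeneous of degree $p^rw$. The local cohomology of $W_n\cO_P$ along the zero section is
\[ W_n\Big(\bigoplus_{m \in \bZ} L^m\Big) \Big/ W_n\Big(\bigoplus_{m \geq 0} L^m\Big), \]
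placed in cohomological degree one, and its part of degree $w = -1$ is $[L]^{-1}$. So $H^i_{Y_0}(Y, [L]^{-1})$ is a direct summand of $H^{i+1}_x(P, W_n\cO)$. By Theorem \ref{A} and duality, the torsion subgroups of $H^q(Y, W_n\omega_Y \otimes [L])$ are uniformly torsion, for every $q$. After inverting $p$, this cohomology group becomes $\bigoplus_{j < n} H^q(Y_K, \omega \otimes L^{p^j})$. It vanishes for $q > d - \kappa(Y_K, L_K)$ by the Kawamata--Viehweg theorem.
\end{proof}

\section{Applications to singularities and rational points}\label{sec_app}

\subsection{Witt--rational singularities in mixed characteristic}

A \emph{quasi--resolution} of a variety $X$ is a proper birational morphism $\pi \colon Q \to X$, where $Q = Y/\Gamma$ is the quotient of a regular quasi--projective variety by a finite group. Quasi--resolutions exist by \cite[Theorem 5.13 and Corollary 5.15]{dJ97}. We also count every resolution as a quasi--resolution, with $\Gamma$ trivial.

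\begin{defn}\label{def_Witt_rat}
Let $X$ be a normal variety of relative dimension $d$.
\begin{itemize}
\item It has \emph{Witt--rational singularities} if, for every quasi--resolution $\pi \colon Q \to X$, the cones of $W_n\cO_X \to R\pi_*W_n\cO_Q$ are uniformly torsion.
\item It is \emph{Witt--Cohen--Macaulay} if the sheaves $\cH^j(W_n\omega_X^\bullet)$ with $j \neq -d$ are uniformly torsion.
\end{itemize}
\end{defn}

The definition of Witt--rationality in \cite{Bau25} also asks for uniform GR vanishing. Here that condition is automatic, by Theorem \ref{B}.

\begin{thm}\label{equivalences}
For a normal variety $X$, the following are equivalent:
\begin{enumerate}
\item $X$ has Witt--rational singularities;
\item there are a proper surjective morphism $f \colon Y \to X$ from a regular variety and an integer $e \geq 0$ such that, for all $n$, multiplication by $p^e$ on $W_n\cO_X$ factors through $W_n\cO_X \to Rf_*W_n\cO_Y$ in the derived category of $W_nX$;
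\item $X$ is Witt--Cohen--Macaulay, and for every alteration $\pi \colon X' \to X$ the cokernels of $\pi_*W_n\omega_{X'} \to W_n\omega_X$ are uniformly torsion.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (1), and take a quasi--resolution $Q = Y/\Gamma \to X$. A fixed power of $p$ on $W_n\cO_X$ factors through $R\pi_*W_n\cO_Q$. Summing over $\Gamma$ then gives (2).

Assume (2). By duality, there are maps $W_n\omega_X^\bullet \to Rf_*W_n\omega_Y^\bullet$ whose composite with the trace is $p^e$. For $j \neq -d$, the sheaf $\cH^j(W_n\omega_X^\bullet)$ vanishes over a dense open subset of $X$. By Kollár's theorem over $K$, its image in $\cH^j(Rf_*W_n\omega_Y^\bullet)$ vanishes after inverting $p$. By Theorem \ref{A}, these images are uniformly torsion. So $X$ is Witt--Cohen--Macaulay.

Given an alteration $\pi \colon X' \to X$, choose a regular quasi--projective alteration $Y' \to Y$ such that $Y' \to X$ factors through $X'$. By Lemma \ref{section}, multiplication by $rp^e$ on $W_n\omega_X^\bullet$ factors through the trace from $Y'$, hence through the trace from $X'$. Taking $\cH^{-d}$ gives (3).

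Assume (3), and let $\pi \colon Q = Y/\Gamma \to X$ be a quasi--resolution. Multiplication by $|\Gamma|$ on $W_n\omega_Q^\bullet$ factors through the pushforward of $W_n\omega_Y[d]$. By Theorem \ref{B}(1), the sheaves $\cH^j(R\pi_*W_n\omega_Q^\bullet)$ with $j \neq -d$ are thus uniformly torsion. In degree $-d$, the trace $\pi_*W_n\omega_Q \to W_n\omega_X$ is injective, and its cokernels are uniformly torsion. So the cones of $R\pi_*W_n\omega_Q^\bullet \to W_n\omega_X^\bullet$ are uniformly torsion. Dualizing gives (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
If $X$ is $+$--rational, then condition (3) of Theorem \ref{equivalences} holds by Lemma \ref{Witt_trace}.

Now let $X$ be Cohen--Macaulay and of klt type, with a resolution $\pi \colon Y \to X$. The klt condition gives $\pi_*\omega_Y = \omega_X$. The main theorem of \cite{BKR25} states that $R^1\pi_*\omega_Y = 0$ for every resolution of a Cohen--Macaulay scheme of klt type. By \eqref{triangle} and induction on $n$, we get $R^1\pi_*W_n\omega_Y = 0$ and $\pi_*W_n\omega_Y = W_n\omega_X$. Every alteration of $X$ is dominated by an alteration of $Y$. So condition (3) follows from Lemma \ref{Witt_trace} applied to $Y$.
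\end{proof}

\subsection{Rational points on singular models}

\begin{cor}\label{cohomology}
Assume that $k$ is perfect, and let $X$ be a proper variety with Witt--rational singularities.
\begin{enumerate}
\item The $F$--isocrystal $H^i(X_0, W\cO) \otimes \bQ$ depends, up to isomorphism, only on the function field of $X_K$.
\item The torsion subgroups of $H^i(X, W_n\cO_X)$, $n \geq 1$, are uniformly torsion.
\item If $H^i(X_K, \cO) = 0$, then $H^i(X_0, W\cO) \otimes \bQ = 0$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $Q = Y/\Gamma \to X$ be a quasi--resolution, and let $\mathcal{C}_n$ be the cone of $R\Gamma(X, W_n\cO) \to R\Gamma(Q, W_n\cO)$. The $\mathcal{C}_n$ are uniformly torsion. By Lemma \ref{special_fibre}, the analogous cone for $X/p$ and $Q/p$ lies in an exact triangle with $\mathcal{C}_1^{\oplus n}$ and $\mathcal{C}_n$. Passing to the special fibres and to the limit, we get $H^i(X_0, W\cO) \otimes \bQ \cong H^i(Q_0, W\cO) \otimes \bQ$. Two proper varieties with the same function field have a common quasi--resolution, so (1) follows.

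Statement (2) holds for $Y$, by Theorem \ref{A} for $Y \to \Spec\Lambda$ and duality. The kernels of $H^i(X, W_n\cO) \to H^i(Y, W_n\cO)$ are uniformly torsion, so it holds for $X$.

If $H^i(X_K, \cO) = 0$, then the groups $H^i(X, W_n\cO)$ are torsion, hence uniformly torsion by (2). In the exact sequence
\[ H^i(X, W_n\cO) \to H^i(X/p, W_n\cO) \to H^{i+1}(X, \cO)^{\oplus n}, \]
the second map lands in the torsion subgroup, whose exponent does not depend on $n$. So the middle terms are uniformly torsion, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By \cite[Corollary 1.3 and Proposition 6.3]{BBE07}, the $F$--isocrystals $H^i(X_0, W\cO) \otimes \bQ$ compute the slope $< 1$ factor of the zeta function of $X_0$, and this factor determines $|X(k')|$ modulo $|k'|$. So (1) follows from Corollary \ref{cohomology}(1).

In (2), $X_0$ is geometrically connected by Zariski's connectedness theorem, so $H^0(X_0, W\cO) \otimes \bQ = W(k)[1/p]$. The higher groups vanish by Corollary \ref{cohomology}(3). The slope $< 1$ factor is therefore that of a point.
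\end{proof}

\end{document}
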